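# Beyond the 2/3 scaling in the Liouville problem for the steady Navier–Stokes equations in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a steady Navier–Stokes flow in $\mathbb R^3$ that has finite Dirichlet integral and vanishes at infinity. We prove that $u\equiv0$ if its vorticity lies in $L^{15/8}$. This improves by a power the exponent $9/5$, which corresponds to Galdi's condition $u\in L^{9/2}$. The proof replaces the usual cut-off functions by solutions of an advection–diffusion equation driven by $u$. We also prove that $u\equiv0$ if $|u|\le C|x|^{-2/3}(\log|x|)^{1/3}$ at infinity, or if one component of $x\times u$ is $O(|x|^{1/4})$. In particular, every axisymmetric flow in this class with bounded $ru_\theta$ is trivial. No smallness is assumed.

## 1. Introduction

A *D-solution* is a smooth solution of
$$-\Delta u+(u\cdot\nabla)u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^3 \tag{1.1}$$
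such that $u(x)\to0$ as $|x|\to\infty$ and $D:=\int|\nabla u|^2<\infty$. We normalize $p$ to vanish at infinity and write
$$\omega=\operatorname{curl}u,\qquad Q=-p-\tfrac12|u|^2,\qquad \Gamma=x_1u_2-x_2u_1,\qquad A_R=\{R<|x|<2R\}.$$
Thus $Q$ is minus the head pressure, and $\Gamma=ru_\theta$ in cylindrical coordinates.

The Liouville problem asks whether every D-solution is zero [7, Remark X.9.4]. The answer is yes in dimension two [8] and in dimensions $d\ge4$ [7]. In dimension three it is open, even for axisymmetric flows. Luo and Yin [15] name it as the problem behind their Liouville theorems for the FENE polymer model. For (1.1) they obtain triviality in mixed Lebesgue spaces with $\frac1{p_1}+\frac1{p_2}+\frac1{p_3}=\frac23$.

### Previous results

The number $2/3$ arises because the energy flux through a sphere of radius $R$ has size $R^2|u|^3$. The resulting threshold is $|u|\sim|x|^{-2/3}$, $|\omega|\sim|x|^{-5/3}$.

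* **Velocity.** Galdi [7, Theorem X.9.5] proved triviality for $u\in L^{9/2}$. Chae and Wolf [5] gave a logarithmic refinement, which does not reach $|u|\le C|x|^{-2/3}$. At that rate, the criteria of Kozono–Terasawa–Wakasugi [11], Seregin–Wang [17] and Tsai [18] require smallness. Wang and Yang [19] treat the cylindrical bound $|u|\le Cr^{-2/3}\log^{-\gamma}(e+r)$ with $\gamma>1/3$.
* **Vorticity.** The conditions $\omega\in L^{9/5}$ [5] and $|\omega|=o(|x|^{-5/3})$ [11] suffice. The endpoint was reached in 2026. Wu [20] replaced $L^{9/5}$ by a weak Lorentz condition, and Llerena [14] showed that $\sup_R\|\omega\|_{L^{9/5}(A_R)}<\infty$ suffices.
* **Second derivatives and head pressure.** Chae [1] proved triviality for $\Delta u\in L^{6/5}$. This has the scaling of the Dirichlet integral but requires control of one more derivative. Other criteria assume a lower bound on $Q$ [2]. The condition $|\nabla Q|=O(|x|^{-5/2})$ also suffices [12].
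* **Swirl.** An axisymmetric D-solution is trivial if $\Gamma\equiv0$ [9, 10], or if $\Gamma\to0$ at infinity, or if $\Gamma\in L^q$ for some $2\le q<\infty$ [3].

### New results

**Theorem 1.** *Every D-solution with $\omega\in L^{15/8}(\mathbb R^3)$ is zero.*

*More generally, let $\frac32<s\le2$. A D-solution is zero if $\omega\in L^s$ and one of $u\times\omega$, $\nabla Q$ belongs to $L^{2s/(2s-1)}$.*

To my knowledge, this is the first improvement of the power $9/5$ under a hypothesis on the vorticity alone. The full problem is the same statement with $2$ in place of $15/8$.

Two consequences are worth recording. First, $u\equiv0$ whenever
$$\int_{|x|>R}|\nabla u|^2=O(R^{-\beta})\quad\text{for some }\beta>\tfrac15 ,$$
because Hölder's inequality then gives $\int_{A_R}|\omega|^{15/8}\le CR^{(3-15\beta)/16}$. The corresponding threshold for $L^{9/5}$ is $\frac13$. Second, the case $s=2$ shows that $\nabla Q\in L^{4/3}$ suffices. This covers $|\nabla Q|=O(|x|^{-\beta})$ for every $\beta>\frac94$.

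**Theorem 2.** *Let $\Phi(R)=R+R^{-1}\int_{A_R}|u|$. There is an absolute constant $C$ such that every D-solution satisfies*
$$D^2\le C\liminf_{R\to\infty}\ \Phi(R)\int_{|x|>R}|u\times\omega|^2. \tag{1.2}$$
*Consequently $u\equiv0$ if, as $|x|\to\infty$, either*

*(a) $|u(x)|=O\big(|x|^{-2/3}(\log|x|)^{1/3}\big)$, or*

*(b) $|\omega(x)|=o(|x|^{-8/5})$.*

**Theorem 3.** *A D-solution is zero if $\int_{B_R}\Gamma^2=O(R^{7/2})$ as $R\to\infty$. This holds in particular if $\Gamma$ is bounded, if $|u_\theta|\le Cr^{-3/4}$, or if $u_\theta\in L^4$.*

Theorem 3 assumes no symmetry and nothing about the other two velocity components.

These theorems do not settle the unconditional Liouville problem. They concern (1.1) only, not the coupled polymer system of [15].

### The idea of Theorem 1

Let $L=-\Delta+u\cdot\nabla$. If a cut-off $\chi$ satisfies $L\chi\ge0$, the sign of $Q$ allows us to discard the cubic energy flux. What remains is
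$$\int\chi|\omega|^2\le2\int\nabla\chi\cdot(\omega\times u).$$
Such a cut-off must follow the flow, and the flow steepens it. We show that diffusion limits this steepening: $\nabla\chi$ is bounded in $L^{2s}$ whenever $\nabla u\in L^s$.

Heuristically, $|\nabla\chi|\sim|\nabla u|^{1/2}$. For $|u|\sim R^{-\alpha}$ and $|\nabla u|\sim R^{-1-\alpha}$, the right side then has size $R^{(3-5\alpha)/2}$ instead of $R^{2-3\alpha}$. So the threshold moves from $\alpha=2/3$ to $\alpha=3/5$.

The use of the maximum principle for $Q$ goes back to Gilbarg and Weinberger [8]. Our gradient bound is an instance of the integral Bernstein method (see [13]). Testing with functions of $Q$, as in Section 4, is used by Chae [1, 2], and on Euler limits in [14, 20]. Section 5 uses a virial identity, in the spirit of the Liouville theorems for Beltrami flows [4, 16], and the integrability of $\nabla^2p$, as in [10].

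## 2. Preliminaries

Integrals without a domain are over $\mathbb R^3$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. We use the following standard facts about D-solutions.

**(F1)** The functions $u$, $p$ and all their derivatives tend to zero at infinity [7, Theorem X.5.1]. In particular they are bounded.

**(F2)** One has $D=\int|\omega|^2$, and $u$ is given by the Biot–Savart law. If $\omega\in L^s$ with $1<s\le2$, the Calderón–Zygmund, Sobolev and Hardy inequalities give
$$\nabla u\in L^s,\qquad u\in L^{3s/(3-s)},\qquad u/|x|\in L^s.$$
This always applies with $s=2$. Also $p=\sum \mathcal R_i\mathcal R_j(u_iu_j)$, where the $\mathcal R_i$ are the Riesz transforms. Hence $p,Q\in L^3$ and $\nabla p,\nabla Q\in L^{3/2}$.

**(F3)** By the div–curl theorem [6], $-\Delta p=\sum\partial_iu_j\partial_ju_i$ lies in the Hardy space $\mathcal H^1$. Hence $\nabla^2p\in L^1$. This is used only in Section 5.

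Equation (1.1) can be written as
$$\nabla Q=\operatorname{curl}\omega+\omega\times u. \tag{2.1}$$
Taking the divergence gives $\Delta Q=u\cdot\operatorname{curl}\omega-|\omega|^2=u\cdot\nabla Q-|\omega|^2$, that is,
$$LQ=|\omega|^2. \tag{2.2}$$
Since $Q\to0$ at infinity, the maximum principle yields
$$0\le Q\le -p. \tag{2.3}$$
If $D>0$, the strong maximum principle gives $Q>0$ everywhere.

**Lemma 4.** *Let $g\ge0$ be bounded and continuous on $[0,\infty)$, and let $G(a)=\int_0^ag$. Then*
$$\int g(Q)|\nabla Q|^2=\int G(Q)|\omega|^2.$$
*In particular, $\nabla Q\in L^2$ and $\operatorname{curl}\omega\in L^2$.*

*Proof.* Suppose first that $g$ vanishes near $0$. Then $G(Q)$ has compact support. Multiply (2.2) by $G(Q)$ and integrate. The transport term is the divergence of the compactly supported field $u\int_0^QG$, so it contributes nothing.

The general case follows by monotone convergence, since $\nabla Q=0$ wherever $Q=0$. For the last assertion, take $g=1$ and use (F1) and (2.1). ∎

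Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$, and put $\zeta_R(x)=\zeta(x/R)$. The formal adjoint of $L$ is $L^*=-\Delta-u\cdot\nabla$, and
$$|L^*\zeta_R|\le C\big(R^{-2}+R^{-1}|u|\big)\mathbf 1_{A_R}. \tag{2.4}$$

## 3. Proof of Theorem 1

### 3.1. An energy inequality without the cubic flux

**Lemma 5.** *Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi\in L^6$, $\nabla\chi\in L^2$ and $L\chi\ge0$. Then*
$$\int\chi|\omega|^2\le2\int\nabla\chi\cdot\nabla Q=2\int\nabla\chi\cdot(\omega\times u). \tag{3.1}$$

*Proof.* By (2.2) and (2.3),
$$L(\chi Q)=\chi|\omega|^2+Q\,L\chi-2\nabla\chi\cdot\nabla Q\ \ge\ \chi|\omega|^2-2\nabla\chi\cdot\nabla Q .$$
The right side is integrable by Lemma 4. Multiply by $\zeta_R$ and integrate. By (2.4) and Hölder's inequality,
$$\Big|\int\zeta_R\,L(\chi Q)\Big|=\Big|\int\chi Q\,L^*\zeta_R\Big|\le C\|\chi\|_6\|Q\|_3\big(R^{-1/2}+\|u\|_{L^6(A_R)}\big).$$
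This tends to $0$ as $R\to\infty$, which proves the inequality in (3.1).

For the equality, note that $\int\nabla(\zeta_R\chi)\cdot\operatorname{curl}\omega=0$. Since $\chi\in L^6$, we have $\nabla(\zeta_R\chi)\to\nabla\chi$ in $L^2$. Hence $\int\nabla\chi\cdot\operatorname{curl}\omega=0$, and (2.1) finishes the proof. ∎

### 3.2. Cut-offs that follow the flow

**Proposition 6.** *Suppose $\omega\in L^s$ with $\frac32<s\le2$. There are functions $\chi_n$, $n\ge1$, satisfying the hypotheses of Lemma 5, such that $\chi_n\to1$ locally uniformly and*
$$\sup_n\|\nabla\chi_n\|_{2s}<\infty .$$

*Proof.* **Step 1: a potential.** Define the smooth functions
$$\mu=\frac4{\langle x\rangle}\Big(|u|^2+\frac1{\langle x\rangle^2}\Big)^{1/2},\qquad \mu_n=\zeta_n\mu .$$
By (F2) and $s>\frac32$, we have $\mu\in L^s$. Differentiating gives
$$|\nabla\mu_n|\le C\langle x\rangle^{-1}(|\nabla u|+\mu),$$
with $C$ independent of $n$. Since $\langle x\rangle^{-1}\in L^{2s}$, Hölder's inequality yields
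$$M:=\sup_n\|\nabla\mu_n\|_{2s/3}<\infty. \tag{3.2}$$
From $|\nabla\langle x\rangle|\le1$ and $\Delta\langle x\rangle\le3/\langle x\rangle$ we get
$$(L+\mu)\langle x\rangle\ge-\frac3{\langle x\rangle}-|u|+\mu\langle x\rangle\ge0. \tag{3.3}$$
Finally, (2.4) gives
$$|L^*\zeta_R|\le C\mu\,\mathbf 1_{A_R}\qquad(R\ge1). \tag{3.4}$$

**Step 2: construction.** Fix $n$. For $k>2n$, solve the linear Dirichlet problem
$$(L+\mu_n)v_k=\mu_n\ \text{ in }B_k,\qquad v_k=0\ \text{ on }\partial B_k .$$
The maximum principle gives $0\le v_k\le1$. Testing with $v_k$ and using $\operatorname{div}u=0$ gives $\int_{B_k}|\nabla v_k|^2\le\int\mu_n$. By Sobolev's inequality, the $v_k$ are also bounded in $L^6$.

By interior elliptic estimates, a subsequence converges in $C^\infty_{\rm loc}$ to a function $\chi=\chi_n$ with $0\le\chi\le1$, $\chi\in L^6$, $\nabla\chi\in L^2$ and
$$L\chi=\mu_n(1-\chi)\ge0. \tag{3.5}$$
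Since $u$ and $\mu_n$ are bounded, interior estimates on unit balls give $\nabla\chi\in L^\infty$. Therefore
$$N:=\|\nabla\chi\|_{2s}<\infty .$$

**Step 3: convergence to 1.** In $B_n$ we have $(L+\mu)(1-\chi)=0$, and on $\partial B_n$ we have $1-\chi\le\langle x\rangle/n$. By (3.3) and comparison,
$$0\le1-\chi_n\le\langle x\rangle/n\quad\text{in }B_n .$$

**Step 4: a pointwise inequality.** Differentiating (3.5) gives
$$L\partial_j\chi=-\partial_ju\cdot\nabla\chi-\mu_n\partial_j\chi+(1-\chi)\partial_j\mu_n .$$
For $\varepsilon>0$, put $w=(|\nabla\chi|^2+\varepsilon^2)^{1/2}$. Computing $L(w^2/2)$ in two ways, we find
$$wLw-|\nabla w|^2=\nabla\chi\cdot L\nabla\chi-|\nabla^2\chi|^2 .$$
Since $|\nabla w|\le|\nabla^2\chi|$ and $\mu_n\ge0$, it follows that
$$Lw\le|\nabla u|\,w+|\nabla\mu_n|. \tag{3.6}$$

Set
$$m=2s-2\in(1,2],\qquad\delta=\frac{m-1}2,\qquad\phi(a)=(1+a)^{-\delta}.$$
On $[0,1]$ we have $0<\phi\le1$, $\phi'<0$, and
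$$\phi''-\frac m{m-1}\frac{(\phi')^2}{\phi}=\frac\delta2(1+a)^{-\delta-2}\ge\frac\delta{16}. \tag{3.7}$$
With $\phi$ and its derivatives evaluated at $\chi$, the chain rule gives
$$L(\phi w^m)=m\phi w^{m-1}Lw+\phi'w^mL\chi-J,$$
where
$$J=m(m-1)\phi w^{m-2}|\nabla w|^2+2m\phi'w^{m-1}\nabla w\cdot\nabla\chi+\phi''w^m|\nabla\chi|^2 .$$
Completing the square in $\nabla w$ and using (3.7), we get $J\ge\frac\delta{16}w^m|\nabla\chi|^2$. Also $\phi'w^mL\chi\le0$. Together with (3.6), this gives
$$\frac\delta{16}w^m|\nabla\chi|^2\le m|\nabla u|w^m+m|\nabla\mu_n|w^{m-1}-L(\phi w^m). \tag{3.8}$$

**Step 5: integration.** Multiply (3.8) by $\zeta_R$, integrate, move $L$ onto $\zeta_R$, and let $\varepsilon\to0$. By (3.4),
$$\frac\delta{16}\int\zeta_R|\nabla\chi|^{2s}\le m\int|\nabla u||\nabla\chi|^{2s-2}+m\int|\nabla\mu_n||\nabla\chi|^{2s-3}+C\int_{A_R}\mu|\nabla\chi|^{2s-2}.$$
The last integral is at most $\|\mu\|_{L^s(A_R)}N^{2s-2}$, which tends to $0$ as $R\to\infty$. Hölder's inequality and (3.2) now give
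$$\frac\delta{16}N^{2s}\le m\|\nabla u\|_sN^{2s-2}+mMN^{2s-3}.$$
Since $N$ is finite,
$$N^3\le \frac{16m}{\delta}\big(\|\nabla u\|_sN+M\big).$$
This bounds $N$ independently of $n$. ∎

### 3.3. Conclusion

Let $V$ be whichever of $\omega\times u$ and $\nabla Q$ lies in $L^{2s/(2s-1)}$, the dual of $L^{2s}$. By Proposition 6, $\nabla\chi_n$ is bounded in $L^{2s}$ and tends to $0$ in distributions. So it tends to $0$ weakly in $L^{2s}$. Dominated convergence and Lemma 5 give
$$D=\lim_{n\to\infty}\int\chi_n|\omega|^2\le2\lim_{n\to\infty}\int\nabla\chi_n\cdot V=0 .$$
Hence $u\equiv0$, which proves the general statement.

Now suppose $\omega\in L^{15/8}$. By (F2), $u\in L^5$. Since $\frac15+\frac8{15}=\frac{11}{15}$, we get $u\times\omega\in L^{15/11}$. For $s=\frac{15}8$ we have exactly $\frac{2s}{2s-1}=\frac{15}{11}$, so the general statement applies. ∎

## 4. Proof of Theorem 2

We may assume $D>0$, so that $Q>0$ everywhere. Fix a smooth function $g_0$ supported in $[1,3]$, with $0\le g_0\le1$ and $\int g_0=1$. For $t>0$ define
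$$g(a)=g_0(a/t),\qquad G(a)=\int_0^ag,\qquad K(a)=\int_0^a(t-G).$$
Then $0\le G\le t$, and $G=t$ on $[3t,\infty)$. Also $0\le K\le3t^2$, $K'\ge0$ and $K''=-g$.

As $t\to0$, we have $\int_{\{Q\ge3t\}}|\omega|^2\to D$. So Lemma 4 gives, for all small $t$,
$$\tfrac12Dt\le\int g(Q)|\nabla Q|^2\le Dt. \tag{4.1}$$

**The inner region.** By (2.2),
$$L\big(K(Q)\big)=K'(Q)|\omega|^2+g(Q)|\nabla Q|^2\ge g(Q)|\nabla Q|^2 .$$
Hence, by (2.4), there is an absolute constant $C_0$ with
$$\int\zeta_R\,g(Q)|\nabla Q|^2\le\int K(Q)\,L^*\zeta_R\le C_0t^2\Phi(R).$$
Choose $t=D/(4C_0\Phi(R))$, which tends to $0$ as $R\to\infty$. For large $R$, (4.1) then gives
$$\tfrac14Dt\le\int(1-\zeta_R)\nabla G(Q)\cdot\nabla Q. \tag{4.2}$$

**The outer region.** Insert (2.1) into (4.2). Since $G(Q)$ has compact support,
$$\int(1-\zeta_R)\nabla G(Q)\cdot\operatorname{curl}\omega=-\int\omega\cdot\big(\nabla\zeta_R\times\nabla G(Q)\big).$$
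By (4.1) and $g^2\le g$, we have $\|\nabla G(Q)\|_2^2\le Dt$. The Cauchy–Schwarz inequality therefore gives
$$\tfrac14Dt\le(Dt)^{1/2}\Big(\|u\times\omega\|_{L^2(|x|>R)}+CR^{-1}D^{1/2}\Big).$$
Squaring and substituting the value of $t$, we obtain
$$D^2\le C\,\Phi(R)\Big(\int_{|x|>R}|u\times\omega|^2+\frac D{R^2}\Big).$$
Since $u\in L^6$, we have $\Phi(R)=O(R^{3/2})$. This proves (1.2).

**Case (a).** Here $\Phi(R)\le CR^{4/3}(\log R)^{1/3}$ for large $R$. As $D>0$, (1.2) provides $c>0$ and a large $R_0$ such that
$$\frac c{R\log R}\le\frac{R^{1/3}}{(\log R)^{2/3}}\int_{|x|>R}|u|^2|\omega|^2\qquad(R\ge R_0).$$
Integrate over $R\ge R_0$. The left side diverges. By Fubini's theorem and (a), the right side is at most
$$C\int_{|x|>R_0}\frac{|x|^{4/3}}{(\log|x|)^{2/3}}\,|u|^2|\omega|^2\le C'D<\infty .$$
This is a contradiction.

**Case (b).** The Biot–Savart law gives
$$|u(x)|\le C\int\frac{|\omega(y)|}{|x-y|^{2}}\,dy=O(|x|^{-3/5}).$$
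Thus $\Phi(R)=O(R^{7/5})$ and $\int_{|x|>R}|u\times\omega|^2=o(R^{-7/5})$. By (1.2), $D=0$. ∎

## 5. Proof of Theorem 3

The energy flux through spheres involves $Q$ and the radial velocity. The next identity controls both by $\Gamma$.

**Lemma 7.** *Let $R>0$, $\rho^2=R^2+|x|^2$ and $X=\rho^{-2}(x_1,x_2,0)$. Every D-solution satisfies*
$$\int\frac{2(R^2+x_3^2)Q+R^2u_3^2+(x\cdot u)^2}{\rho^4}=\int\frac{\Gamma^2}{\rho^4}+\int u\cdot\Delta X. \tag{5.1}$$

*Proof.* For a smooth compactly supported field $Y$, equation (1.1) and $-p=Q+\frac12|u|^2$ give
$$\int\Big(Q\operatorname{div}Y+\tfrac12|u|^2\operatorname{div}Y-\sum_{i,j}u_iu_j\partial_jY_i\Big)=\int u\cdot\Delta Y. \tag{5.2}$$
Put $b=x_1u_1+x_2u_2$. Direct differentiation gives
$$\operatorname{div}X=\frac{2(R^2+x_3^2)}{\rho^4},\qquad\sum_{i,j}u_iu_j\partial_jX_i=\frac{u_1^2+u_2^2}{\rho^2}-\frac{2b(b+x_3u_3)}{\rho^4}.$$
Using $(x_1^2+x_2^2)(u_1^2+u_2^2)=b^2+\Gamma^2$ and $x\cdot u=b+x_3u_3$, we obtain
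$$\tfrac12|u|^2\operatorname{div}X-\sum_{i,j}u_iu_j\partial_jX_i=\frac{R^2u_3^2+(x\cdot u)^2-\Gamma^2}{\rho^4}.$$

Take $Y=\zeta_\Lambda X$ in (5.2), with $\Lambda\ge R$. The terms containing derivatives of $\zeta_\Lambda$ are bounded by
$$\frac C{\Lambda^2}\int_{A_\Lambda}(Q+|u|^2)+\frac C{\Lambda^3}\int_{A_\Lambda}|u|\le C\Big(\|Q\|_{L^3(A_\Lambda)}+\|u\|^2_{L^6(A_\Lambda)}+\Lambda^{-1/2}\|u\|_6\Big),$$
which tends to $0$ as $\Lambda\to\infty$.

The remaining quadratic terms in $u$ are integrable by Hardy's inequality. The term $u\cdot\Delta X$ is integrable because $|\Delta X|\le C\rho^{-3}\in L^{6/5}$. The term containing $Q$ is nonnegative, so it is integrable by Fatou's lemma. Letting $\Lambda\to\infty$ proves (5.1). ∎

*Proof of Theorem 3.* Let $R$ be large. Summing the hypothesis over dyadic annuli gives $\int\Gamma^2\rho^{-4}\le CR^{-1/2}$. Also
$$\Big|\int u\cdot\Delta X\Big|\le C\|u\|_6\|\rho^{-3}\|_{6/5}\le CR^{-1/2}.$$
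Write $\nu=x/|x|$ and $f=Q+(u\cdot\nu)^2$. All terms on the left of (5.1) are nonnegative, so
$$\int_{A_R}f\le CR^{3/2}. \tag{5.3}$$

Next put
$$h=|\nabla^2p|+R^{-1}\big(|\nabla p|+|\nabla Q|\big)+R^{-2}|p|,\qquad\varepsilon_R=\int_{A_R}h .$$
By (F2), (F3) and Hölder's inequality, $\varepsilon_R\to0$ as $R\to\infty$. By (5.3) and Chebyshev's inequality, there is $\sigma\in(R,2R)$ such that the sphere $S=\partial B_\sigma$ satisfies
$$\int_Sf\le CR^{1/2},\qquad\int_Sh\le\frac{3\varepsilon_R}R .$$
In particular $\int_S|\nabla Q|\le3\varepsilon_R$. The two-dimensional embedding $W^{2,1}(\mathbb S^2)\subset L^\infty(\mathbb S^2)$, rescaled to $S$, and (2.3) give
$$\sup_SQ\le\sup_S|p|\le C\int_Sh\le\frac{C\varepsilon_R}R .$$

Finally, integrate (2.2) over $B_\sigma$ and use $Q|u\cdot\nu|\le Q^{1/2}f$:
$$\int_{B_R}|\omega|^2\le\int_S\big(Q\,u\cdot\nu-\partial_\nu Q\big)\le\Big(\sup_SQ\Big)^{1/2}\int_Sf+3\varepsilon_R\le C\varepsilon_R^{1/2}+3\varepsilon_R .$$
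Letting $R\to\infty$ gives $D=0$. The listed special cases follow from $\Gamma=ru_\theta$ and Hölder's inequality. ∎
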